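\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Forced semi-geostrophic equation]{Non-unique solutions of the forced semi-geostrophic equation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Yudovich's uniqueness theorem does not extend to the forced semi-geostrophic equation on the two dimensional torus. A forcing which is arbitrarily small in $L^1_tL^\infty_x$ and smooth for positive times can generate two weak solutions from the state of rest, both uniformly close to a constant. One of them has modulus of continuity $|\log r|^{-\alpha}$ for any prescribed $\alpha<1$, which is impossible for $\alpha>1$. The proof rests on two almost equal densities whose Monge--Amp\`ere potentials have very different Hessians.

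\bigskip

CLASSIFICATION CODE: 35Q86, 35J96, 35A02.
\end{abstract}

\maketitle

\section{Introduction}

The two dimensional semi-geostrophic equation (SG) in dual variables, with forcing $f$,
\begin{equation}\label{sg}
\begin{split}
\partial_t\rho+U\cdot\nabla\rho&=f,\\
U=\np\psi,\qquad \det(I+D^2\psi)&=\rho,
\end{split}
\end{equation}
is a model for large scale atmospheric flow and the formation of fronts \cite{Ho,CP}. The density $\rho$ is the inverse potential vorticity, and $\frac12|x|^2+\psi$ is required to be convex. We write $\np=J\nabla=(-\partial_2,\partial_1)$, where $J$ is the rotation by $\pi/2$. The opposite sign convention for $U$ differs by a reflection. We work on $\T^2=(\R/2\pi\Z)^2$, where $\rho$ has mean one and $f$ has mean zero. Replacing the determinant by its linearization $1+\Delta\psi$ turns \eqref{sg} into the Euler equation with vorticity $\rho-1$.

Global weak solutions of SG in dual variables go back to Benamou and Brenier \cite{BB}. Cullen and Feldman \cite{CF} obtained Lagrangian solutions in physical variables. Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF} obtained Eulerian ones on $\T^2$ when $\rho$ is bounded away from zero and infinity; see also the survey \cite{Fi}. This class of densities is the counterpart of bounded vorticity. For the Euler equation, Yudovich's argument \cite{Yu} gives uniqueness for bounded initial vorticity and any $f\in L^1_tL^\infty_x$. For SG, Loeper \cite{Lo} proved uniqueness of H\"older continuous solutions, and Feldman and Tudorascu \cite{FT} proved weak-strong uniqueness under a uniform convexity assumption. To our knowledge it has remained open, with or without forcing, whether Yudovich's theorem extends to \eqref{sg}.

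We give a negative answer for the forced equation. Non-uniqueness in the presence of a force was discovered by Vishik \cite{Vi} for the 2D Euler equation with vorticity in $L^p$, $p<\infty$, and by Albritton, Bru\'e and Colombo \cite{ABC} for Leray solutions of the Navier--Stokes equations. The recent preprints \cite{Ch,Co,HQSZ} contain further non-uniqueness results for the 2D Euler equation, including the unforced case. In all the Euler examples the vorticity is necessarily unbounded. Here the density stays arbitrarily close to a constant, and the loss of uniqueness is caused by the nonlinearity of the Monge--Amp\`ere operator.

\subsection{The equation for the difference of two solutions}

Let $(\rho,\psi)$ be a smooth solution of \eqref{sg}. Denote
\[
H=I+D^2\psi,\qquad A=\cof H=JHJ^T,\qquad L=\dv(A\nabla\,\cdot\,)=A:D^2 .
\]
Let $(\wt\rho,\wt\psi)$ be another solution with the same forcing. Put $\sigma=\wt\rho-\rho$ and $\Phi=\wt\psi-\psi$, normalized to have mean zero. Then
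\begin{equation}\label{diff}
\partial_t\sigma+\wt U\cdot\nabla\sigma+\np\Phi\cdot\nabla\rho=0,\qquad \sigma=L\Phi+\det D^2\Phi .
\end{equation}
In terms of the mean zero function $\phi=L^{-1}\sigma$, this reads
\begin{equation}\label{lin}
\partial_t\sigma+U\cdot\nabla\sigma+\np\phi\cdot\nabla\rho=\dv R,\qquad L\phi=\sigma,
\end{equation}
with
\begin{equation}\label{R}
R=(\Phi-\phi)\np\rho-\sigma\np\Phi .
\end{equation}
We call \eqref{lin} with $R=0$ the linearized equation. The forcing is absent from \eqref{diff}. We may therefore design $\rho$ to amplify $\sigma$ and then read off $f$ from \eqref{sg}. The difficulty is to obtain infinite amplification in finite time while $\int\|f\|_{L^\infty}\,dt$ remains finite.

\subsection{Weak solutions and main result}

Let $\mathcal K$ be the set of measurable functions $\rho$ on $\T^2$ with mean one and $\frac12\le\rho\le\frac32$. Each $\rho\in\mathcal K$ determines a potential $\psi=\psi[\rho]\in C^1(\T^2)$; see Subsection \ref{sec-aux}.

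\begin{Definition}
Let $f\in L^1_tL^\infty_x$ have zero spatial mean. A weakly-$*$ continuous curve $t\mapsto\rho(t)\in\mathcal K$ is a weak solution of \eqref{sg} if
$\partial_t\rho+\dv(\rho\np\psi[\rho])=f$ in the sense of distributions.
\end{Definition}

Let $\mathcal C^\alpha$ be the space with norm
\[
\|g\|_{\mathcal C^\alpha}=\|g\|_{L^\infty}+\sup_{0<|x-y|\le1/2}|g(x)-g(y)|\,\big|\log|x-y|\big|^{\alpha}.
\]

\begin{Theorem}\label{thm}
Let $0<\alpha<1$ and $\varepsilon>0$. There is a forcing $f\in C^\infty((0,\infty)\times\T^2)$ with zero spatial mean, vanishing for $t\ge\varepsilon$ and satisfying
\[
\int_0^\infty\|f(t)\|_{L^\infty}\,dt\le\varepsilon,
\]
for which \eqref{sg} has two weak solutions $\rho,\wt\rho$ on $[0,\infty)$ such that
\begin{itemize}
\item[(i)] $\rho(0)=\wt\rho(0)=1$, and $\rho(t)\ne\wt\rho(t)$ for every $t>0$;
\item[(ii)] $\|\rho(t)-1\|_{\mathcal C^\alpha}\le\varepsilon$ and $\|\wt\rho(t)-1\|_{L^\infty}\le\varepsilon$ for every $t\ge0$;
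\item[(iii)] $\rho\in C([0,\infty);\mathcal C^\alpha)$, and $\rho$ is smooth for $t>0$.
\end{itemize}
\end{Theorem}

The range of $\alpha$ is optimal up to the endpoint. Indeed, for $\alpha>1$ a weak solution in $L^\infty_t\mathcal C^\alpha$ is the only weak solution with its initial value and forcing (Lemma \ref{le-ws}). Our forcing is integrable but unbounded in time, and the theorem does not decide the case $f=0$.

Section \ref{sec-scheme} describes the scheme and estimates the forcing that it generates. Section \ref{sec-proof} constructs a linear amplifier, turns it into a nonlinear iteration step, and proves Theorem \ref{thm}.

\section{An amplification scheme for the forced equation}\label{sec-scheme}

Fix $0<\alpha<1$. Each stage of the construction depends on a large real parameter $N$, and we set
\begin{equation}\label{par}
\tau=\frac1N,\quad a=N^{-\frac{1+\alpha}2},\quad a_0=\frac{4\log N}N,\quad M=e^{20N},\quad \varepsilon_N=N^{-\frac{1-\alpha}3}.
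\end{equation}
The letter $C$ and the symbols $\lesssim$ and $O(\cdot)$ refer to absolute constants. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\sigma\|_{-1}=\|\nabla\Delta^{-1}\sigma\|_2$ for $\sigma$ of mean zero, and $\langle\sigma,\chi\rangle=\int\sigma\chi\,dx$ without conjugation. Fourier series are written as $\sigma=\sum\sigma_kw_k$ with $w_k=e^{-ik\cdot x}$. We fix a smooth nondecreasing function $\zeta$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$.

We first explain the idea. We shall find two densities within $O(a)$ of $1$ that differ only by $O(a_0)$. In a tiny ellipse, the first has Hessian $H=\diag(\Lambda^{-1},\Lambda)$ with $\log\Lambda\approx aN$, while the second has $H=I$. A change of size $a_0$ in the density thus switches a strong shear on or off. While the shear is off, a weak wave transfers part of $\sigma$ to a high frequency. The shear then lowers this frequency and increases the $H^{-1}$ norm by almost $\Lambda$. A gain of $e^{CN}$ takes about $1/a$ such cycles, so it costs only $a+a_0/a\to0$ in $L^1_tL^\infty_x$.

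The growth within one cycle is the Orr mechanism \cite{Orr}, and its repetition is a chain of echoes as in \cite{BM,DM}. The eccentric potential is in the spirit of Wang's examples \cite{Wa}. The idea that errors can climb through infinitely many scales in finite time is due to Lorenz \cite{Lor}. We realize it by compactness from finite chains of stages; compare \cite{Co} for a compactness criterion for non-uniqueness in the Euler equation.

Given a smooth $\psi(t,x)$, let $H$, $\rho=\det H$ and $U$ be as above, and define
\begin{equation}\label{Q}
Q=\partial_tH+U\cdot\nabla H+JH-HJ .
\end{equation}
Since $AH=HA=\rho I$, we have $A:(JH-HJ)=0$, and hence
\begin{equation}\label{fQ}
\partial_t\rho+U\cdot\nabla\rho=A:Q .
\end{equation}

\begin{Definition}\label{def-prog}
A \emph{phase} is a smooth function $\psi$ on $\R\times\T^2$ such that
\begin{equation}\label{phase}
\begin{gathered}
e^{-N}I\le H\le e^NI,\qquad \|\psi\|_{C^3(\R\times\T^2)}\le M,\\
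|\rho-1|\le C_0a,\qquad -C_0H\le Q\le C_0H .
\end{gathered}
\end{equation}
A \emph{program} of length $r$ is a list of phases $\psi^1,\dots,\psi^r$ whose densities satisfy
\begin{equation}\label{jump}
\|\rho^i(\tau)-\rho^{i+1}(0)\|_\infty\le C_0a_0\qquad(2\le i<r).
\end{equation}
Here $C_0$ is an absolute constant, fixed by the constructions of Subsection \ref{sec-blocks}. We denote by $S^i$ the solution operator, from time $0$ to time $\tau$, of the equation linearized at $\psi^i$. The \emph{propagator} of the program is $S=S^r\cdots S^1$.
\end{Definition}

A program and a number $0<\delta\le M^{-2}$ define a smooth solution of \eqref{sg} as follows. Put $s_i=i\delta^2+(i-1)\tau$ and $\rho^0=\rho^{r+1}=1$. On $[s_i,s_i+\tau]$, $1\le i\le r$, let $\rho(t)=\rho^i(t-s_i)$. On the \emph{transition} $[s_i-\delta^2,s_i]$, $1\le i\le r+1$, let
\begin{equation}\label{glue}
\rho(t)=(1-\zeta_i)\rho^{i-1}(t-s_{i-1})+\zeta_i\rho^i(t-s_i),\qquad \zeta_i=\zeta\big(1+\delta^{-2}(t-s_i)\big).
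\end{equation}
For $t\ge s_{r+1}$ let $\rho=1$. Define $f=\partial_t\rho+\np\psi[\rho]\cdot\nabla\rho$. By the facts recalled in Subsection \ref{sec-aux}, $f$ is smooth and $|\nabla\psi[\rho]|\lesssim1$. Clearly $f$ has zero mean.

During a phase, \eqref{fQ} and \eqref{phase} give $|f|\le2C_0\rho$. A transition contributes $O(a_0+M^2\delta^2)$ to $\int\|f\|_\infty dt$, except that the first two and the last contribute $O(a)$. Therefore
\begin{equation}\label{cost}
\int\|f\|_\infty\,dt\lesssim a+ra_0 .
\end{equation}
Moreover $|\rho-1|\lesssim a$ and $|\nabla\rho|\lesssim M^2$. Using the first bound for $|x-y|\ge M^{-6}$ and the second for $|x-y|<M^{-6}$, we obtain
\begin{equation}\label{mod}
\|\rho(t)-1\|_{\mathcal C^\alpha}\lesssim aN^\alpha=N^{-\frac{1-\alpha}2}.
\end{equation}

\section{Proof of the main theorem}\label{sec-proof}

\subsection{The Monge--Amp\`ere operator and auxiliary lemmas}\label{sec-aux}

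We use two groups of known results.

\smallskip
(MA) For $\rho\in\mathcal K$ there is a unique periodic function $\psi[\rho]$ of mean zero such that $P=\frac12|x|^2+\psi[\rho]$ is convex and solves $\det D^2P=\rho$ in the Aleksandrov sense. These functions are uniformly bounded in $C^{1,\gamma}$ for some $\gamma>0$, and $\psi[\rho]$ is smooth if $\rho$ is. See \cite{CE,Ca} and \cite[Section 2]{ACDF}. If $\rho$ is Dini continuous, then $\psi[\rho]\in C^2$, with a bound depending only on the modulus of continuity \cite{JW,Lo}.

\smallskip
(T) Let $U$ be bounded, divergence free and in $L^1_tBV_x$, and let $g\in L^1_tL^\infty_x$. For each bounded initial value, $\partial_tv+U\cdot\nabla v=g$ has a unique bounded weak solution, and $\|v(t)\|_p\le\|v(0)\|_p+\int_0^t\|g\|_p$ for $p=2,\infty$ \cite{Am}.

\smallskip
The set $\mathcal K$ is compact in $H^{-1}$. By uniqueness and the $C^{1,\gamma}$ bound, $\rho\mapsto\psi[\rho]$ is continuous from this topology to $C^1$. Convexity bounds $\nabla\psi[\rho]$ uniformly in $BV$, so (T) applies to the velocity of every weak solution. If $\rho$ is smooth in $(t,x)$, then so is $\psi[\rho]$, by the implicit function theorem.

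\begin{Lemma}\label{le-ex}
Let $\rho_0\in\mathcal K$, let $f$ have zero mean, and assume $\|\rho_0-1\|_\infty+\int_0^\infty\|f\|_\infty\le\frac12$. Then there is a weak solution with $\rho(0)=\rho_0$ and $\|\rho(t)-1\|_\infty\le\|\rho_0-1\|_\infty+\int_0^t\|f\|_\infty$.
\end{Lemma}

\begin{proof}
On successive intervals $[jh,(j+1)h]$, solve the transport equation with the frozen velocity $\np\psi[\rho(jh)]$. By (T), these approximations stay in $\mathcal K$ and obey the stated bound. They are equicontinuous in $H^{-1}$. As $h\to0$, a subsequence converges in $H^{-1}$ locally uniformly in time. The velocities then converge locally uniformly, so the limit is a weak solution.
\end{proof}

In the next three lemmas, $m\ge1$ is an arbitrary number.

\begin{Lemma}\label{le-ma}
Let $\rho,\wt\rho\in\mathcal K$, and suppose that $\psi=\psi[\rho]\in C^{1,1}$ satisfies $m^{-1}I\le H\le mI$. Then
\begin{equation}\label{ma1}
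\|\nabla\Phi\|_2\le2m\|\sigma\|_{-1}.
\end{equation}
If also $\psi$ is smooth and $|D^3\psi|\lesssim m$, then the field \eqref{R} satisfies
\begin{equation}\label{ma2}
\|R\|_2\lesssim m^7\|\sigma\|_2^{3/2}.
\end{equation}
\end{Lemma}

\begin{proof}
By mollification we may assume that $\wt\rho$ is smooth. Since the determinant is quadratic and cofactor matrices are divergence free, $\sigma=\frac12\dv((A+\wt A)\nabla\Phi)$. Testing with $\Phi$ and using $\wt A\ge0$ gives \eqref{ma1}.

Let $g=\|\nabla\Phi\|_\infty$, and let $\nabla\Phi(x_0)=gn$ with $|n|=1$. Since $D^2\Phi\ge-mI$, we have
\[
\Phi(x_0+z)\ge\Phi(x_0)+gn\cdot z-\tfrac m2|z|^2 .
\]
Taking $z$ to be a period shows $g\le\sqrt2\pi m$. Taking $z=\ell n$ with $\ell=g/m$ gives $\Phi(x_0+\ell n)-\Phi(x_0)\ge g\ell/2$. Hence $\Phi(x+\ell n)-\Phi(x)\ge g\ell/4$ for $|x-x_0|\le\ell/8$. The $L^2$ norm of this difference is at most $\ell\|\nabla\Phi\|_2$. Thus $g\ell\lesssim\|\nabla\Phi\|_2$, and so
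\[
\|\nabla\Phi\|_\infty\lesssim m\|\sigma\|_{-1}^{1/2}.
\]

Finally let $\chi=L^{-1}(\Phi-\phi)$. Testing with $\chi$ and $\Delta\chi$ gives $\|D^2\chi\|_2\lesssim m^3\|\Phi-\phi\|_2$. Since $L(\Phi-\phi)=-\det D^2\Phi$,
\[
\|\Phi-\phi\|_2^2=-\int\chi\det D^2\Phi=\frac12\int(\cof D^2\chi)\nabla\Phi\cdot\nabla\Phi
\lesssim\|D^2\chi\|_2\|\nabla\Phi\|_2\|\nabla\Phi\|_\infty .
\]
So $\|\Phi-\phi\|_2\lesssim m^5\|\sigma\|_{-1}^{3/2}$. Together with $|\nabla\rho|\lesssim m^2$, these bounds give \eqref{ma2}.
\end{proof}

The following is a forced version of the uniqueness results in \cite{Lo,FT}.

\begin{Lemma}\label{le-ws}
Let $\rho,\wt\rho$ be weak solutions with the same forcing on a time interval on which $\psi[\rho]$ satisfies $m^{-1}I\le H\le mI$. If they agree at one time, they agree on the whole interval. This applies in particular if $\rho\in L^\infty_t\mathcal C^\alpha$ with $\alpha>1$.
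\end{Lemma}

\begin{proof}
We have $\partial_t\sigma=-\dv(U\sigma+\wt\rho\np\Phi)$. With $u=\Delta^{-1}\sigma$, it follows that
\[
\frac12\frac d{dt}\|\sigma\|_{-1}^2=\int\nabla U\,\nabla u\cdot\nabla u-\int\wt\rho\,\np\Phi\cdot\nabla u=O\big(m\|\sigma\|_{-1}^2\big)
\]
by \eqref{ma1}. Apply Gr\"onwall's inequality in both time directions. The last claim follows from (MA) and $\det H\ge\frac12$, since $|\log r|^{-\alpha}$ is a Dini modulus for $\alpha>1$.
\end{proof}

The linearized equation is a transport equation perturbed by a bounded operator. It is therefore well posed for $L^2$ data of mean zero, which we allow to be complex. The next estimate is linear in $m$, rather than exponential.

\begin{Lemma}\label{le-en}
Let $\psi$ be smooth, with $m^{-1}I\le H\le mI$ and $-C_0H\le Q\le C_0H$. Let $\sigma\in L^\infty_tL^2_x$ solve \eqref{lin} for some $R\in L^\infty_tL^2_x$. Then
\[
\|\sigma(t)\|_{-1}\lesssim m\Big(\|\sigma(0)\|_{-1}+\int_0^t\|R\|_2\Big)\qquad(0\le t\le1).
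\]
\end{Lemma}

\begin{proof}
We may take $\sigma$ real. The quantity $E=\int A\nabla\phi\cdot\nabla\phi=\int H\np\phi\cdot\np\phi$ lies between $m^{-1}\|\sigma\|_{-1}^2$ and $m\|\sigma\|_{-1}^2$, and
\[
E'=-2\langle\partial_t\sigma,\phi\rangle-\int\partial_tA\,\nabla\phi\cdot\nabla\phi .
\]
The term $\int\phi\np\phi\cdot\nabla\rho$ vanishes. Since $\phi\in L^\infty_tH^2_x$, the transport term contributes
\[
-2\int L\phi\;U\cdot\nabla\phi=\int\big(2(\nabla U)A-U\cdot\nabla A\big)\nabla\phi\cdot\nabla\phi .
\]
Here $(\nabla U)A=J(H-I)A=\rho J-JA$, and $\rho J$ is antisymmetric. Since $\partial_tA+U\cdot\nabla A+JA-AJ=JQJ^T$, we arrive at
\[
E'=-\int Q\np\phi\cdot\np\phi+2\int R\cdot\nabla\phi\le C_0E+2m^{1/2}\|R\|_2E^{1/2}.
\]
Gr\"onwall's inequality concludes the proof.
\end{proof}

We record two further facts about the linearized equation. First, for $\chi\in C^1_tH^1_x$ and $\omega\in C_tH^1_x$,
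\begin{equation}\label{dual}
\frac d{dt}\langle\sigma,\chi\rangle=\langle\sigma,\partial_t\chi+U\cdot\nabla\chi+\omega\rangle+\langle\phi,\np\chi\cdot\nabla\rho-L\omega\rangle .
\end{equation}
Second, $\sigma_kw_k$ is the average of $e^{ik\cdot y}\sigma(\cdot+y)$ over $y\in\T^2$. Thus, if $S$ is a product of solution operators and $S_y$ is the same product for the potentials translated by $y$, then
\begin{equation}\label{trans}
\max_y\|S_y\sigma\|_{-1}\ge|\sigma_k|\,\|Sw_k\|_{-1}.
\end{equation}

\begin{Lemma}[Plane waves]\label{le-wave}
Let $\xi,q\in\R^2$ satisfy $|\xi|\le|q|$ and $\nu:=q^\perp\cdot\xi\ne0$. Let $0<\eta\le\frac12$, $\vartheta\in\R$, and
\[
\psi=-\eta|q|^{-2}\cos\theta,\qquad \theta=q\cdot x+\vartheta .
\]
There are $Z,W\in C^1([0,\tau];H^1(\R/2\pi\Z))$, independent of $\vartheta$, with $Z(\tau,\theta)=e^{i\theta}$, such that $\chi=e^{i\xi\cdot x}Z(t,\theta)$ and $\omega=e^{i\xi\cdot x}W(t,\theta)$ solve
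\begin{equation}\label{adj}
\partial_t\chi+U\cdot\nabla\chi+\omega=0,\qquad L\omega=\np\chi\cdot\nabla\rho\qquad\text{on }\R^2 .
\end{equation}
In the norms $\|\sum Z_je^{ij\theta}\|_\pm^2=\sum|\xi+jq|^{\pm2}|Z_j|^2$, they satisfy $\|Z\|_++\|W\|_+\lesssim|\xi+q|$. The mean of $Z(0,\cdot)$ is
\begin{equation}\label{c}
c=\frac{\tau\eta\nu}2\Big(\frac1{|\xi|^2}-\frac1{|q|^2}\Big)+O\Big(\tau\eta^2\frac{|\xi+q|}{|\xi|}\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\partial_*=q^\perp\cdot\nabla$. We have $\rho=1+\eta\cos\theta$ and
\[
U\cdot\nabla=\eta|q|^{-2}\sin\theta\,\partial_*,\quad \np\chi\cdot\nabla\rho=\eta\sin\theta\,\partial_*\chi,\quad L=\Delta+\eta|q|^{-2}\cos\theta\,\partial_*^2 .
\]
On functions of the stated form, $\partial_*=i\nu$. Put $\xi_j=\xi+jq$, let $\mathcal L_0$ be the Fourier multiplier $-|\xi_j|^2$, and let $\mathcal L=\mathcal L_0-\eta\nu^2|q|^{-2}\cos\theta$. Then \eqref{adj} becomes
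\[
W=\mathcal L^{-1}(i\eta\nu\sin\theta\,Z),\qquad \partial_tZ=-\mathcal BZ,\qquad \mathcal BZ=(|q|^{-2}+\mathcal L^{-1})(i\eta\nu\sin\theta\,Z).
\]
For every $j$ we have $|\nu|\le|q||\xi_j|$ and $|\nu|\le|\xi_j||\xi_{j\pm1}|$. Thus multiplication by $\nu^2|q|^{-2}\cos\theta$ and by $\nu\sin\theta$ have norm at most $1$ from $\|\cdot\|_+$ to $\|\cdot\|_-$. In particular $\mathcal L^{-1}=\mathcal L_0^{-1}+O(\eta)$ from $\|\cdot\|_-$ to $\|\cdot\|_+$. Also
\[
\frac{|\nu|}{|q|^2}\,\frac{|\xi_{j\pm1}|}{|\xi_j|}\le\frac{|\nu|}{|q|^2}+\frac{|\nu|}{|q||\xi_j|}\le2 .
\]
So $\mathcal B$ has norm $O(\eta)$ for $\|\cdot\|_+$, and $Z=e^{(\tau-t)\mathcal B}e^{i\theta}$ and $W$ obey the stated bounds. Moreover
\[
Z(0)=e^{i\theta}+\frac{\tau\eta\nu}2\big(|q|^{-2}+\mathcal L_0^{-1}\big)(e^{2i\theta}-1)
\]
up to an error $O(\tau\eta^2|\xi+q|)$ in $\|\cdot\|_+$. Taking the mean gives \eqref{c}.
\end{proof}

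\subsection{Building blocks}\label{sec-blocks}

We take $N$ large throughout. The potentials $\psi_\on$ and $\psi_\off$ below are supported in the closed unit disc. They and all their rotations can therefore be regarded as functions on $\T^2$.

\smallskip
\emph{The eccentric potential.} Define $\mu$ by $\mu(0)=0$ and
\[
\mu'(s)=\big(a_0\zeta(s)+(a-a_0)\zeta(s-N)\big)\,\zeta(2N-s).
\]
Each derivative $\mu^{(j)}$, $1\le j\le6$, is $O(a)$, and is $O(a_0)$ on $(-\infty,N]$. The number $\Lambda=e^{\mu(2N)}$ satisfies
\begin{equation}\label{Lam}
\tfrac12aN\le\log\Lambda\le2aN .
\end{equation}
The functions $X(s)=e^{-s+\mu(s)/2}$ and $Y(s)=e^{-s-\mu(s)/2}$ have negative derivatives. Hence the ellipses
\[
x_1^2/X(s)^2+x_2^2/Y(s)^2=1
\]
foliate $\R^2\setminus\{0\}$ and define a smooth function $s(x)$. We set $s(0)=\infty$ and
\[
P=\tfrac12e^{-2s(x)},\qquad \psi_\on=P-\tfrac12|x|^2,\qquad \rho_\on=\det D^2P .
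\]
Then $\psi_\on=0$ for $|x|\ge1$. In the \emph{core} $\{s>2N\}$ we have
\begin{equation}\label{core}
P=\tfrac12(\Lambda^{-1}x_1^2+\Lambda x_2^2),\qquad \rho_\on=1 .
\end{equation}

Fix $s_0$, and let $G=\diag(X(s_0),Y(s_0))$ and $\hat P(z)=e^{2s_0}P(Gz)$. Then $\hat P=\frac12e^{-2u}$, where $u=s(Gz)-s_0$ solves
\[
e^{-2u}=e^{-\hat\mu(u)}z_1^2+e^{\hat\mu(u)}z_2^2,\qquad \hat\mu(u)=\mu(s_0+u)-\mu(s_0).
\]
The implicit function theorem gives
\begin{equation}\label{norm}
\big\|\hat P-\tfrac12|z|^2\big\|_{C^6(\{|u|\le2\})}\lesssim a,
\end{equation}
with $a_0$ in place of $a$ if $s_0\le N-3$. Since $\det G=e^{-2s_0}$, at $x=Gz$ we have
\[
D^2P=e^{-2s_0}G^{-1}D^2\hat P\,G^{-1},\qquad \rho_\on=\det D^2\hat P,\qquad \np P\cdot\nabla_x=\np\hat P\cdot\nabla_z .
\]
Note that $e^{-2s_0}G^{-2}=\diag(e^{-\mu(s_0)},e^{\mu(s_0)})$. We conclude that $\|\psi_\on\|_{C^3}\le e^{4N}$ and, everywhere,
\begin{equation}\label{on}
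\begin{gathered}
(2\Lambda)^{-1}I\le D^2P\le2\Lambda I,\qquad |\rho_\on-1|\lesssim a,\\
-CD^2P\le\np P\cdot\nabla D^2P\le CD^2P .
\end{gathered}
\end{equation}

Let $\mathcal R_t=e^{tJ}$ and consider $\psi(t,x)=\psi_\on(\mathcal R_tx)$. Its Hessian satisfies $\partial_tH=HJ-JH+Jx\cdot\nabla H$. Hence $Q=(U+Jx)\cdot\nabla H$, which is the rotation of $\np P\cdot\nabla D^2P$. By \eqref{on}, $\psi$ is a phase. If $x(t)$ is a trajectory of its velocity, then $z=\mathcal R_tx$ solves $\dot z=\np P(z)$. In the core this gives
\begin{equation}\label{F}
z(t)=F_tz(0),\qquad F_t=\begin{pmatrix}\cos t&-\Lambda\sin t\\ \Lambda^{-1}\sin t&\cos t\end{pmatrix},
\end{equation}
and $s(z(t))$ is constant.

\smallskip
\emph{A round potential with almost the same density.} For integers $j\in[N-5,2N+1]$, let $X_j=X(j)$, $Y_j=Y(j)$ and
\[
h_j=\big(\zeta(s-j+1)-\zeta(s-j)\big)(\rho_\on-1),\qquad h=\sum_jh_j .
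\]
We have $h=\rho_\on-1$ where $s\ge N-4$. Elsewhere both functions are $O(a_0)$, by \eqref{norm}. Each $h_j$ vanishes in the core and is supported in $\{|x_1|\le3X_j,\ |x_2|\le3Y_j\}$. At most two of the supports contain a given point. By \eqref{norm} and the choice of $a_0$,
\[
|\partial_1^i\partial_2^lh_j|\lesssim aX_j^{-i}Y_j^{-l}\quad(i+l\le3),\qquad Y_j/X_j=e^{-\mu(j)}\le e^{-a_0(N-6)}\le N^{-3}.
\]
As the supports are so thin, we can invert the Monge--Amp\`ere operator approximately by integrating in $x_2$. Define
\[
g_j(x)=\int_0^{x_2}(x_2-y)h_j(x_1,y)\,dy,\qquad \psi_j=\zeta\big(2-|x_2|/X_j\big)g_j,\qquad \psi_\off=\sum_j\psi_j .
\]
We have $\partial_2^2g_j=h_j$. For $|x_2|\le2X_j$ and $i\le3$, we have $|\partial_1^ig_j|\lesssim aY_jX_j^{1-i}$ and $|\partial_1^i\partial_2g_j|\lesssim aY_jX_j^{-i}$. The cutoff equals $1$ near the support of $h_j$. Thus
\[
D^2\psi_j=\diag(0,h_j)+O(aN^{-3}),\qquad |x_2||D^3\psi_j|\lesssim|x_2||\nabla h_j|+aN^{-3}.
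\]
Summing over the $O(N)$ values of $j$ yields
\[
D^2\psi_\off=\diag(0,h)+O(N^{-2}),\qquad |x_2||D^3\psi_\off|\lesssim a .
\]
Since $\nabla\psi_\off=0$ on $\{x_2=0\}$, we also have $|\nabla\psi_\off|\lesssim a|x_2|$. Therefore $\|\psi_\off\|_{C^3}\le e^{4N}$ and
\begin{equation}\label{off}
|D^2\psi_\off|\lesssim a,\qquad |\nabla\psi_\off||D^3\psi_\off|\lesssim1,\qquad |\det(I+D^2\psi_\off)-\rho_\on|\lesssim a_0 .
\end{equation}
Finally $\psi_\off=0$ in the core, because the segment from $(x_1,0)$ to $x$ lies in the core whenever $x$ does.

\smallskip
\emph{One cycle.} Let $b=\zeta(s-2N-2)$ and $\wt b=\zeta(s-2N)$. Both are supported in the core, and $\wt b=1$ near the support of $b$. Their derivatives of order $j\le4$ are $O(e^{3jN})$, and $\|b\|_2\gtrsim e^{-2N}$. Set
\[
\lambda=e^{15N},\qquad \xi=(\lambda,0),\qquad q=F_\tau^T\xi-\xi=\lambda(\cos\tau-1,-\Lambda\sin\tau),\qquad \eta=\frac1N .
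\]
By \eqref{Lam}, $\Lambda\tau\to\infty$. So $|q|$ and $|\xi+q|$ equal $(1+o(1))\lambda\Lambda\tau$, while $\nu=\lambda^2\Lambda\sin\tau$. The constant and the functions of Lemma \ref{le-wave} satisfy
\begin{equation}\label{gain}
c=\big(\tfrac12+o(1)\big)\Lambda N^{-3},\qquad \|Z\|_{H^1}+\|W\|_{H^1}\lesssim\Lambda .
\end{equation}
For $\vartheta\in[0,2\pi]$ let
\[
\psi_\vartheta=\psi_\off-\eta|q|^{-2}\,\wt b\,\cos(q\cdot x+\vartheta).
\]
The two terms have disjoint supports. The derivatives of order $j\le3$ of the second are $O(\eta|q|^{j-2})$. By \eqref{off}, the time independent function $\psi_\vartheta$ is a phase with $\frac12I\le H\le2I$, and its density is $\rho_\on+O(a_0)$.

For $j\ge0$, the $j$-th \emph{cycle} consists of the phase $\psi_\vartheta\circ\mathcal R_{j\tau}$ followed by the phase $\psi_\on\circ\mathcal R_{j\tau+t}$. Within a cycle and between consecutive cycles, the density jumps by $O(a_0)$. Let $T_{j,\vartheta}$ be the product of the two solution operators. It is strongly continuous in $\vartheta$, and by Lemma \ref{le-en} its norm on $H^{-1}$ is at most $C\Lambda$. Define
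\[
T_j=\frac1{2\pi}\int_0^{2\pi}e^{i\vartheta}T_{j,\vartheta}\,d\vartheta,\qquad
\chi_j=\frac{(be^{i\xi\cdot x})\circ\mathcal R_{j\tau}}{\|\nabla(be^{i\xi\cdot x})\|_2}.
\]

\begin{Lemma}\label{le-cycle}
For every $\sigma\in L^2$ of mean zero,
$|\langle T_j\sigma,\chi_{j+1}\rangle-c\langle\sigma,\chi_j\rangle|\le e^{-N}\|\sigma\|_{-1}$.
\end{Lemma}

\begin{proof}
We take $j=0$. For other $j$, rotate all test functions. Let $\sigma(t)$ solve the linearized equation during the first phase, with $\sigma(0)=\sigma$.

For the second phase, use \eqref{dual} with $\omega=0$ and $\chi=(be^{i\xi\cdot x})\circ F_{\tau-t}\mathcal R_t$. By \eqref{F}, this function is transported by $U$. By \eqref{core}, $\nabla\rho=0$ on its support. Since $b\circ F_\tau=b$, we get
\begin{equation}\label{cyc1}
\big\langle T_{0,\vartheta}\sigma,(be^{i\xi\cdot x})\circ\mathcal R_\tau\big\rangle=\big\langle\sigma(\tau),be^{i(\xi+q)\cdot x}\big\rangle .
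\end{equation}

For the first phase, let $\chi,\omega$ be as in Lemma \ref{le-wave}. Near the support of $b$, the potential $\psi_\vartheta$ is the plane wave of that lemma. Applying \eqref{dual} to $b\chi$ and $b\omega$ gives
\[
\frac d{dt}\langle\sigma(t),b\chi\rangle=\langle\sigma(t),r_1\rangle+\langle\phi,r_2\rangle,
\]
where
\[
r_1=\chi\,U\cdot\nabla b,\qquad r_2=\chi\np b\cdot\nabla\rho-2A\nabla b\cdot\nabla\omega-\omega\,A:D^2b .
\]
By Lemma \ref{le-en}, $\|\sigma(t)\|_{-1}+\|\phi\|_{H^1}\lesssim\|\sigma\|_{-1}$. For a $2\pi$-periodic function $V$, the $L^2$ norm of $V(q\cdot x+\vartheta)$ on the unit disc is $O(\|V\|_2)$. On the support of $b$ we have $|U|\le|q|^{-1}$ and $|\nabla U|\lesssim1$. So \eqref{gain} gives $\|\nabla r_1\|_2\lesssim e^{6N}\Lambda$.

The function $r_2$ is a sum of a bounded number of terms $g\,e^{i\xi\cdot x}V(\theta)$. Here $g$ is a first or second derivative of $b$, and $\|V\|_2\lesssim|q|\Lambda\lesssim\lambda\Lambda^2$. Since $q^\perp\cdot\nabla$ acts on $e^{i\xi\cdot x}V(\theta)$ as multiplication by $i\nu$, one integration by parts gives
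\[
|\langle\phi,g\,e^{i\xi\cdot x}V(\theta)\rangle|\lesssim\frac{|q|}{|\nu|}\|g\|_{C^1}\|V\|_2\|\phi\|_{H^1}\lesssim e^{9N}\Lambda^2\|\sigma\|_{-1}.
\]
Integrating in time and using $Z(\tau,\theta)=e^{i\theta}$, we find
\[
e^{i\vartheta}\big\langle\sigma(\tau),be^{i(\xi+q)\cdot x}\big\rangle=\big\langle\sigma,be^{i\xi\cdot x}Z(0,q\cdot x+\vartheta)\big\rangle+O\big(e^{11N}\|\sigma\|_{-1}\big).
\]
Averaging over $\vartheta$ replaces $Z(0,\cdot)$ by its mean $c$. Now use \eqref{cyc1} and divide by $\|\nabla(be^{i\xi\cdot x})\|_2\ge\lambda\|b\|_2\gtrsim e^{13N}$.
\end{proof}

\begin{Lemma}[Amplifier]\label{le-amp}
For every $\Gamma\ge1$ there is $\Gamma'\ge1$ such that the following holds for all large $N$. For each $k\in\Z^2$ with $0<|k|\le e^{\Gamma N}$, there is a program of length $r\le\Gamma'/a$ with
\[
\|Sw_k\|_{-1}\ge e^{\Gamma N},\qquad \|S^j\cdots S^i\|_{H^{-1}\to H^{-1}}\le e^{\Gamma'N}\quad(1\le i\le j\le r).
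\]
\end{Lemma}

\begin{proof}
Let $K=\lceil\Gamma_1N/\log\Lambda\rceil$, with $\Gamma_1=\Gamma_1(\Gamma)$ chosen below. By \eqref{Lam}, $K\le2\Gamma_1/a+1$, so $K\log N=o(N)$. By \eqref{gain}, both $|c|^K$ and $(C\Lambda)^K$ are of the form $\Lambda^Ke^{o(N)}$.

Let $\sigma^*=-\Delta\overline{\chi_0}$, so that $\|\sigma^*\|_{-1}=\langle\sigma^*,\chi_0\rangle=1$. Iterating Lemma \ref{le-cycle} gives
\[
\big|\langle T_{K-1}\cdots T_0\sigma^*,\chi_K\rangle-c^K\big|\le Ke^{-N}(C\Lambda)^{K-1}\le\tfrac12|c|^K .
\]
The operator $T_{K-1}\cdots T_0$ is an average of unimodular multiples of the products $T=T_{K-1,\vartheta_{K-1}}\cdots T_{0,\vartheta_0}$. Hence we can fix the angles so that $\|T\sigma^*\|_{-1}\ge e^{-N}\Lambda^K$.

We have $\sum|\sigma^*_l|\lesssim\|\sigma^*\|_{H^2}\le e^{CN}$, and $\|Tw_l\|_{-1}\le2\pi(C\Lambda)^K/|l|$ for all $l\ne0$. So there are an absolute constant $C_1$ and some $l\in\Z^2\setminus\{0\}$ with
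\begin{equation}\label{l}
\|Tw_l\|_{-1}\ge e^{-C_1N}\Lambda^K,\qquad |l|\le e^{(C_1+1)N}.
\end{equation}
Rotating all the cycles by a multiple of $\pi/2$, we may assume that $l^\perp\cdot k\ne0$ and $l\cdot k\le0$.

It remains to transfer the mode $k$ to the mode $l$. Put $d=|k|+|l|$. Let $\psi^1$ be the plane wave of Lemma \ref{le-wave} with the new parameters
\[
\xi=k,\qquad q=l-k,\qquad \vartheta=0,\qquad \eta=d^{-5}/N .
\]
It is periodic, and it is a phase. We have $|k|<|q|\le d$, $|\nu|\ge1$ and $|k|^{-2}-|q|^{-2}\ge d^{-4}$. By \eqref{dual} and \eqref{adj}, the coefficient of $w_l$ in $S^1w_k$ is the number \eqref{c} for these parameters. Its modulus is at least $d^{-9}/(4N^2)$.

The program consists of $\psi^1$ followed by the $K$ cycles, all translated by a common vector chosen according to \eqref{trans}. By \eqref{l},
\[
\|Sw_k\|_{-1}\ge\frac{d^{-9}}{4N^2}\,e^{(\Gamma_1-C_1)N}\ge e^{\Gamma N}
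\]
if $\Gamma_1=10(\Gamma+C_1+2)$. The length is $2K+1$, and every product of consecutive solution operators has norm at most $C(C\Lambda)^K$. So $\Gamma'=5\Gamma_1$ suffices.
\end{proof}

\subsection{Main iteration result}

Let $\Gamma'$ be given by Lemma \ref{le-amp} for $\Gamma=401$, and set $B=2\Gamma'+1000$. The inductive hypothesis is
\begin{equation}\label{iter}
\|\sigma\|_{-1}\ge e^{-BN},\qquad \|\sigma\|_2\le e^{-(B-200)N}.
\end{equation}

\begin{Proposition}\label{prop}
Let $N$ be large and $N'=(1-200/B)N$. Let $\sigma^0$ have mean zero and satisfy \eqref{iter} and $\|\sigma^0\|_\infty\le\frac14$. Then on $[0,\varepsilon_N]$ there are a smooth solution $\rho$ and a weak solution $\wt\rho$ of \eqref{sg}, with the same smooth forcing $f$, such that
\begin{itemize}
\item[(a)] $\rho=1$ and $f=0$ near both ends of the interval;
\item[(b)] $\int\|f\|_\infty\,dt\le\varepsilon_N$ and $\sup_t\|\rho(t)-1\|_{\mathcal C^\alpha}\le\varepsilon_N$;
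\item[(c)] $\wt\rho(0)=1+\sigma^0$, and $\wt\rho(\varepsilon_N)-1$ satisfies \eqref{iter} with $N'$ in place of $N$;
\item[(d)] up to a spatial translation, $(\rho,f)$ belongs to a finite set depending only on $N$.
\end{itemize}
\end{Proposition}

\begin{proof}
Put $\delta=e^{-BN'}=e^{-(B-200)N}$. Note that
\begin{equation}\label{delta}
\delta^{1/2}=e^{-\Gamma'N}M^{-20}.
\end{equation}

\emph{Step 1: choice of the program.} By \eqref{iter}, $\|\sigma^0\|_2\le e^{200N}\|\sigma^0\|_{-1}$. So the modes with $|k|>2e^{200N}$ carry at most a quarter of $\|\sigma^0\|_{-1}^2$. One of the $O(e^{400N})$ remaining modes therefore satisfies
\[
|\sigma^0_k|\gtrsim e^{-200N}\|\sigma^0\|_{-1}\ge e^{-400N}\delta .
\]
Take the program of Lemma \ref{le-amp} for this $k$, one program having been fixed in advance for each $k$. Translate it according to \eqref{trans}, so that
\begin{equation}\label{big}
\|S\sigma^0\|_{-1}\ge3\delta .
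\end{equation}
Let $(\rho,f)$ be the solution defined by this program and $\delta$ in Section \ref{sec-scheme}. Since $r\le\Gamma'/a$, for large $N$ we have $r\le N$ and $s_{r+1}<\varepsilon_N$, and \eqref{cost} and \eqref{mod} imply (b). The same holds for every initial segment of the program. Let $\wt\rho$ be a weak solution from Lemma \ref{le-ex} with initial value $1+\sigma^0$, and let $\sigma=\wt\rho-\rho$.

\emph{Step 2: estimates while the difference is small.} Consider an interval $[0,t]$ on which $\|\sigma\|_{-1}\le M\delta$. Apply (T) to \eqref{diff}. During the phases, \eqref{ma1} gives $\|\nabla\Phi\|_2\lesssim M^2\delta$. During the transitions, $\|\nabla\Phi\|_2\lesssim1$. Since $|\nabla\rho|\lesssim M^2$, on $[0,t]$ we have
\begin{equation}\label{L2}
\|\sigma\|_2\le\delta+CM^4\delta+CNM^2\delta^2\le M^5\delta .
\end{equation}
By \eqref{ma2}, it follows that during the phases
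\begin{equation}\label{Rsmall}
\|R\|_2\le M^{15}\delta^{3/2}.
\end{equation}
Apply Lemma \ref{le-en} with $m=e^N$. On each phase, $\sigma$ differs by at most $M^{16}\delta^{3/2}$ in $H^{-1}$ from the linearized solution with the same value at the start of that phase. On each transition, $\sigma$ changes by $O(\delta^2)$ in $H^{-1}$, because $\partial_t\sigma=\dv(\rho U-\wt\rho\,\wt U)$ and this flux is bounded.

\emph{Step 3: stopping.} Let $i_*$ be the first index $i\ge1$ with $\|\sigma(s_i+\tau)\|_{-1}\ge2\delta$. If there is none, put $i_*=r$. For $i\le i_*$ we have $\|\sigma(s_i)\|_{-1}\le3\delta$. As long as the hypothesis of Step 2 holds, Lemma \ref{le-en} and \eqref{Rsmall} improve it to
\[
\|\sigma\|_{-1}\le Ce^N\delta\le\tfrac12M\delta .
\]
By continuity in $H^{-1}$, this bound holds on all of $[0,s_{i_*}+\tau]$.

Suppose that the threshold $2\delta$ is not reached at the end of any phase. Summing the errors of Step 2, and using Lemma \ref{le-amp} and \eqref{delta}, we obtain
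\[
\|\sigma(s_r+\tau)-S\sigma^0\|_{-1}\le2r\,e^{\Gamma'N}M^{16}\delta^{3/2}\le\delta .
\]
This contradicts \eqref{big}. Hence $2\delta\le\|\sigma(s_{i_*}+\tau)\|_{-1}\le\frac12M\delta$.

\emph{Step 4: return to rest.} Replace the program by its first $i_*$ phases. This does not change $(\rho,f)$ on $[0,s_{i_*}+\tau]$. Keep $\wt\rho$ on that interval, and continue it with the new forcing by Lemma \ref{le-ex}.

The last transition changes $\sigma$ by $O(\delta^2)$ in $H^{-1}$, and \eqref{L2} still holds at its end. From then on $\rho=1$ and $U=0$. So $\|\sigma\|_2$ does not increase, and $\partial_t\sigma=\dv R$ with $R$ obeying \eqref{Rsmall}. At time $\varepsilon_N$ we thus have
\[
\|\sigma\|_{-1}\ge2\delta-C\delta^2-M^{15}\delta^{3/2}\ge\delta=e^{-BN'},\qquad
\|\sigma\|_2\le e^{100N}\delta\le e^{-(B-200)N'},
\]
where we used $N'\ge N/2$. This proves (c). Property (a) holds by construction. Property (d) holds because there are finitely many choices of $k$ and $i_*$.
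\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Let $N_n=(1-200/B)^{-n}N_0$ for $n\ge-1$, and $t_n=\sum_{j\ge n}\varepsilon_{N_j}$ for $n\ge0$. This series is geometric. Choose $N_0$ so large that Proposition \ref{prop} applies to every $N\ge N_0$, and so that $t_0\le\min(\varepsilon,\frac18)$ and $e^{-BN_0}\le\frac18$.

Fix an integer $m\ge0$. The function $e^{-BN_m}\cos x_1$ satisfies \eqref{iter} with $N=N_m$. Start from it at time $t_{m+1}$, and apply Proposition \ref{prop} with $N=N_n$ on $[t_{n+1},t_n]$, successively for $n=m,\dots,0$. We obtain two solutions $\rho^{(m)}$ and $\wt\rho^{(m)}$ on $[t_{m+1},t_0]$ with a common smooth forcing $f^{(m)}$. By (T) and (b),
\begin{equation}\label{sup}
\|\wt\rho^{(m)}(t)-1\|_\infty\le e^{-BN_m}+t_n\qquad(t_{m+1}\le t\le t_n).
\end{equation}
In particular, the $L^\infty$ hypothesis of the proposition holds at every step. By (a) and (c),
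\begin{equation}\label{sep}
\|\wt\rho^{(m)}(t_0)-\rho^{(m)}(t_0)\|_{-1}\ge e^{-BN_{-1}} ,
\end{equation}
and the right side is independent of $m$.

By (d) and a diagonal argument, along a subsequence $(\rho^{(m)},f^{(m)})$ converges in $C^\infty([t_n,t_0]\times\T^2)$ for every $n$. The limit $(\rho,f)$ is a smooth solution on $(0,t_0]$. It satisfies $\int_0^{t_0}\|f\|_\infty\le t_0$, and $\|\rho(t)-1\|_{\mathcal C^\alpha}\le\varepsilon_{N_n}$ for $t\le t_n$.

On each $[t_n,t_0]$, the curves $\wt\rho^{(m)}$ take values in $\mathcal K$ and are equicontinuous in $H^{-1}$. A further subsequence converges in $C([t_n,t_0];H^{-1})$ for every $n$, and the velocities converge uniformly. The limit $\wt\rho$ is a weak solution on $(0,t_0]$ with the same forcing $f$. By \eqref{sup}, $\|\wt\rho(t)-1\|_\infty\le t_n$ for $t\le t_n$. Thus $\rho$ and $\wt\rho$ are weak solutions on $[0,t_0]$ with initial value $1$. By \eqref{sep}, they differ at time $t_0$.

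For $t\ge t_0$, set $f=0$ and $\rho=1$, and continue $\wt\rho$ by Lemma \ref{le-ex}. Properties (ii) and (iii) follow. Since $\rho$ is smooth for $t>0$, Lemma \ref{le-ws} applies on every compact subinterval of $(0,\infty)$. It shows that $\rho(t)\ne\wt\rho(t)$ for all $t>0$, which is (i). \qed

\end{document}
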